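# Minimax estimation of a multidimensional diffusion at every sampling frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic diffusion in $\mathbb R^d$ is observed at times $0,h,\dots,nh=T$. We determine the minimax risks of its diffusion matrix and its drift jointly in $(n,h)$, from bounded time horizon to fixed sampling interval. For $d\ge3$ and a $\beta$-Hölder diffusion matrix, the squared $L^2$ risk is of exact order
$$n^{-\frac{2\beta}{2\beta+d}}+(h^2/n)^{\frac{2\beta}{2\beta+d+4}}+T^{-\frac{2\beta}{d-2}}.$$
For fixed $h$ this gives the multidimensional counterpart of the theorem of Gobet, Hoffmann and Reiß, with a different degree of ill-posedness. The results hold for reversible diffusions with any bounded $h$, and for non-reversible diffusions with $h$ below a constant independent of $n$.

## 1. Introduction

### 1.1 The main theorem

Let
$$dX_t=b(X_t)\,dt+\sqrt{2a(X_t)}\,dW_t\quad\text{in }\mathbb R^d,\qquad X_0\sim\mathrm{Unif}[0,1]^d,$$
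with $\mathbb Z^d$-periodic coefficients. The generator is $L=a:\nabla^2+b\cdot\nabla$, and $P_t=e^{tL}$. We observe $X_0,X_h,\dots,X_{nh}$ and put $T=nh$.

Fix $M>1$ and a non-integer $\beta>2$. Hölder norms are maxima over entries. We use three classes.

- $\Theta$ consists of all $\theta=(a,b)$ with $a$ symmetric, $a\ge M^{-1}I$, $\|a\|_{C^\beta}\le M$ and $\|b\|_{C^{\beta-1}}\le M$.
- $\Theta_{\rm rev}\subset\Theta$ is the reversible class: $L=\nu^{-1}\nabla\cdot(\nu a\nabla)$ for some positive $C^1$ probability density $\nu$ on the torus.
- $\Theta_{\rm iso}\subset\Theta_{\rm rev}$ is the isotropic class: $a=fI$ with $f$ scalar.

Let $\|\cdot\|$ be the norm of $L^2([0,1]^d)$. For a class $\mathcal F$ put
$$\mathcal R_a=\inf_{\hat a}\sup_{\mathcal F}E\|\hat a-a\|^2,\qquad \mathcal R_b=\inf_{\hat b}\sup_{\mathcal F}E\|\hat b-b\|^2.$$
Define $\kappa_1(T)=e^{-T}$, $\kappa_2(T)=e^{-\sqrt T}$, and $\kappa_d(T)=T^{-2\beta/(d-2)}$ for $d\ge3$.

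**Theorem 1.** *There is $h_0=h_0(d,\beta,M)\in(0,1]$ with the following property. Let $H\ge1$ and $T\ge1$. Suppose that either $\mathcal F=\Theta$ and $h\le h_0$, or $\mathcal F\in\{\Theta_{\rm rev},\Theta_{\rm iso}\}$ and $h\le H$.*

*(a) For $d\ge2$ and $\mathcal F\in\{\Theta,\Theta_{\rm rev}\}$,*
$$\mathcal R_a\asymp n^{-\frac{2\beta}{2\beta+d}}+(h^2/n)^{\frac{2\beta}{2\beta+d+4}}+\kappa_d(T).$$

*(b) For $d\ge1$ and $\mathcal F=\Theta_{\rm iso}$,*
$$\mathcal R_a\asymp n^{-\frac{2\beta}{2\beta+d}}+(h/n)^{\frac{2\beta}{2\beta+d+2}}+\kappa_d(T).$$

*(c) For $d\ge1$ and each of the three classes,*
$$\mathcal R_b\asymp T^{-\frac{2(\beta-1)}{2\beta+d-2}}+(h/n)^{\frac{2(\beta-1)}{2\beta+d+2}}.$$

*Constants depend only on $d,\beta,M,H$. For $d\le2$, read $\kappa_d(cT)$ in the upper bounds and $\kappa_d(CT)$ in the lower bounds.*

The lower bound in (a) holds even if $b=0$ is known. The lower bound in (b) holds in the submodel $L=\nabla\cdot(f\nabla)$. For $d\ge3$, part (a) gives three phases.

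| Sampling interval | Squared risk | Limiting factor |
|---|---|---|
| $h\le n^{-\frac{2\beta+2}{2\beta+d}}$ | $T^{-\frac{2\beta}{d-2}}$ | regions the path never visits |
| $n^{-\frac{2\beta+2}{2\beta+d}}\le h\le n^{-\frac2{2\beta+d}}$ | $n^{-\frac{2\beta}{2\beta+d}}$ | regression noise |
| $h\ge n^{-\frac2{2\beta+d}}$ | $(h^2/n)^{\frac{2\beta}{2\beta+d+4}}$ | averaging between observations |

For $d=2$, the shortest horizon that permits the regression rate has order $(\log n)^2$.

### 1.2 Previous results and what is new

**Dimension one.** Hoffmann [12] obtained the high-frequency rate. Gobet, Hoffmann and Reiß [9] found the minimax rates of both coefficients for fixed $h$. Chorowski [5] constructed a volatility estimator that is optimal at both extremes. He raised the question of joint asymptotics in $h$ and $T$, which he expected to be "particularly challenging".

**Higher dimensions, high frequency.** Hoffmann and Ray [13] obtained the regression rate for $L=\nabla\cdot(f\nabla)$ when $nh^2\to0$, under a smoothness condition depending on the sampling scheme. Gloter and Yoshida [8], the starting point of this paper, treat matrices and general mixing covariates. For Hölder classes their bound is, up to logarithms,
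$$n^{-2\beta/(2\beta+d)}+h^2+T^{-2\beta/d}.$$
Their lower bound concerns only the first term. The first term in (c) is the familiar rate for continuous observations; see [7, 19].

**Higher dimensions, fixed $h$.** For $L=\nabla\cdot(f\nabla)$, Nickl [18] proved consistency and found the minimax rate for the transition operator. Alberti, Barnes, Jambhale and Nickl [1] removed his geometric hypotheses. Their error bound for $f$ is $n^{-(\beta-1)/(2\beta+d+2)}$, in $L^1$, with no matching lower bound for $f$.

To my knowledge, Theorem 1 gives:

1. the first minimax rates for the coefficients at fixed $h$ in dimension $d\ge2$, including full matrices and non-reversible drifts;
2. the first minimax rates across all the intermediate sampling regimes, even for $d=1$;
3. the sharp replacements, for elliptic diffusions, of both extra terms in [8].

In particular, at fixed $h$ the optimal error is $n^{-\beta/(2\beta+d+2)}$ for a scalar diffusivity and $n^{-\beta/(2\beta+d+4)}$ for a matrix.

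Several cited papers use reflecting boundaries and Sobolev classes, so these comparisons concern the exponents. We use the periodic setting of [7, 19]. We do not treat adaptation, computational cost, or the general covariates and compositional classes of [8]. We also leave open non-reversible diffusions with $h>h_0$, where aliasing [10] becomes an issue.

### 1.3 Method

We first show that finitely many conditional moments determine $(a,b)$ in a bi-Lipschitz way, uniformly in $h$. Fitting these moments gives a pilot estimator. The pilot estimates the unobserved time derivative in the backward Kolmogorov equation, which we then solve pointwise for $(a,b)$. The leading bias of this last step affects only $b$.

Fitting finite-time moments was proposed in physics [14, 16]. Lemma 4 is a form of the inverse source problem with final observation [20]. The eigenfunction identity in Section 3 is from [18], and the use of several eigenfunctions is from [1]. Pointwise recovery from several solutions appears in [3]. Lemma 5 uses the pointwise regularity method of [4].

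## 2. Conditional moments

Constants $c,C>0$ depend only on $d,\beta,M,H$. We use two standard facts, uniformly over $\Theta$.

**(G)** By Aronson's Gaussian bounds [2], the transition density of $X$ modulo $\mathbb Z^d$ is at most $Ct^{-d/2}$ for $t\le2H+2$. It is at least $c$ for $1\le t\le2H+2$.

**(S)** By Schauder theory [15, 17] and interpolation, periodic functions satisfy
$$\|P_tg\|_{C^{s'}}\le Ct^{-(s'-s)/2}\|g\|_{C^s},\qquad \|g\|_{C^{\beta+1}}\le C(\|Lg\|_{C^{\beta-1}}+\|g\|_\infty).$$
Here $t\le H$, and $0\le s\le s'\le\beta+1$ are fixed exponents, each zero or non-integer.

On $\Theta_{\rm rev}$ we have $\nabla\log\nu=a^{-1}(b-\operatorname{div}a)$, so $\nu\ge c$ and $\|\nu\|_{C^\beta}\le C$. Fix a non-integer $\beta'\in(\max(3,\beta),\beta+1)$ and put $\eta=1-3/\beta'$.

We define a vector $\Xi^x$ of test functions in two cases. The constants $h_0$ and $N$ are chosen in Section 3.

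- **Case A: $h\le h_0$.** Put $\Xi^x(y)=(z,\frac12z\otimes z)$, where $z=(y-x)/\sqrt h$. In this case the constants of Sections 2 and 3 do not depend on $h_0$ or $H$.
- **Case B: $h_0<h\le H$, reversible classes.** Let $\Xi^x=\Xi$ list the set $\mathcal T_N$ of functions $\cos(2\pi k\cdot y)$ and $\sin(2\pi k\cdot y)$ with $|k|_\infty\le N$.

For $0\le t\le1$ put
$$U^x_t=P_{ht}\Xi^x,\qquad \Phi_t(x)=U_t^x(x).$$
A dot denotes $\partial_t$, so $\dot U^x=hLU^x$. For a symmetric matrix $S$ and a vector $v$ define
$$R_x(S,v)=\big(h\,S:\nabla^2+\sqrt h\,v\cdot\nabla\big)U_1^x(y)\big|_{y=x}.$$
The backward equation gives
$$R_x\big(a(x),\sqrt h\,b(x)\big)=\dot\Phi_1(x).\tag{1}$$

In Case A, $\Phi_t=(\mu_t,\chi_t)$ with
$$\mu_t(x)=h^{-1/2}E_x[X_{ht}-x],\qquad \chi_t(x)=(2h)^{-1}E_x[(X_{ht}-x)^{\otimes2}].$$
Writing $u\odot v=\frac12(u\otimes v+v\otimes u)$, we have
$$U_t^x=\big(z+\mu_t,\ \tfrac12z\otimes z+z\odot\mu_t+\chi_t\big).\tag{2}$$
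Substituting (2) in the backward equation gives
$$\dot\mu=hL\mu+\sqrt h\,b,\qquad \dot\chi=hL\chi+a+\sqrt h\,B\mu,\qquad \Phi_0=0,\tag{3}$$
where $(B\mu)_{ij}=(a\nabla\mu_j)_i+(a\nabla\mu_i)_j+(b\odot\mu)_{ij}$, the indices denoting coordinates.

**Lemma 2.** *In both cases,*
$$\|\Phi_t\|_{C^\beta}+\sqrt h\|\Phi_t\|_{C^{\beta+1}}+\|\dot\Phi_t\|_\infty\le C\qquad(0\le t\le1),$$
$$\|\dot\Phi_t\|_{C^\beta}+\sqrt h\|\dot\Phi_t\|_{C^3}\le C\qquad(\tfrac12\le t\le1).$$
*In Case A also $\|\mu_t\|_{C^{\beta-1}}+\|\dot\mu_t\|_{C^{\beta-1}}\le C\sqrt h$ for $0\le t\le1$.*

*Proof.* Case B follows from (S), since $\dot\Phi_t=hP_{ht}L\Xi$. In Case A, (3) gives
$$\dot\mu_t=\sqrt hP_{ht}b,\qquad \dot\chi_t=P_{ht}a+\sqrt h\int_0^tP_{h(t-u)}B\dot\mu_u\,du.$$
By (S), $\|\dot\mu_t\|_{C^s}\le C\sqrt h\,(ht)^{(\beta-1-s)/2}$ for $s\in\{\beta-1,\beta,\beta'\}$. In particular $\|B\dot\mu_u\|_{C^{\beta-1}}\le Cu^{-1/2}$. For the same three values of $s$, the last term of $\dot\chi_t$ therefore has $C^s$ norm at most $C(ht)^{(\beta-s)/2}$. Together with integration in $t$, this proves everything except the $C^{\beta+1}$ bound.

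Since $\|LP_ua\|_{C^{\beta-1}}\le Cu^{-1/2}$, we also get $\|\dot\chi_t-a\|_{C^{\beta-1}}\le C\sqrt h$. Then (3) gives $\|hL\Phi_t\|_{C^{\beta-1}}\le C\sqrt h$. The elliptic estimate in (S) finishes the proof. ∎

Put $|g|_*=\|g\|_{C^2}+\sqrt h\|g\|_{C^3}$. Interpolating the bounds of Lemma 2 gives
$$|\Phi_t-\Phi_s|_*\le C|t-s|^\eta.\tag{4}$$

## 3. Stability, uniformly in the sampling interval

For periodic $g$ with Fourier coefficients $g_k$, define the dual pair of norms
$$\|g\|_\pm^2=\sum_k(1+4\pi^2h|k|^2)^{\pm1}|g_k|^2.$$
Thus $\|g\|_+^2=\|g\|^2+h\|\nabla g\|^2$. The product rule and duality give
$$\|\phi g\|_\pm\le C(\|\phi\|_\infty+\sqrt h\|\nabla\phi\|_\infty)\|g\|_\pm.\tag{5}$$
Splitting frequencies at $h^{-1/2}$ and using Jackson's theorem gives
$$\|g\|^2\le C\|g\|_-^2+Ch^s\|g\|_{C^s}^2.\tag{6}$$

Primes mark objects belonging to a second parameter $\theta'$, and $\delta$ marks differences, as in $\delta L=L-L'$. Put
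$$D=D(\theta,\theta')=\|\delta a\|_-+\sqrt h\|\delta b\|_-.$$
By (5),
$$\|\delta L\,g\|_-\le Ch^{-1/2}D|g|_*,\qquad \|\delta B\,g\|_-\le CD\big(|g|_*+h^{-1/2}\|g\|_\infty\big).\tag{7}$$

**Theorem 3.** *One can choose $h_0$, $N$ and $c_0>0$ so that, for all $\theta,\theta'\in\mathcal F$:*

*(i) $cD\le\|\Phi_1-\Phi'_1\|_+\le CD$;*

*(ii) $\|\dot\Phi_1-\dot\Phi_1'\|\le CD$;*

*(iii) $|R_x(S,v)|\ge c_0|(S,v)|$ for all $x,S,v$.*

We begin with a linear estimate. Write
$$[G]=\sup_{s\ne t}\frac{\|G_t-G_s\|_-}{|t-s|^\eta},\qquad |F|_0=\sup_t\|F_t\|.$$

**Lemma 4.** *Let $\dot w=hL'w+G_t+F_t$ on $[0,1]$, with $w_0=0$. Then*
$$\sup_t\|w_t\|_+\le C(\|G_0\|_-+[G]+|F|_0).$$
*If $h$ is below a constant depending only on $d,\beta,M$, then also*
$$\|G_0\|_-\le C(\|w_1\|_++[G]+|F|_0).$$

*Proof.* Write $L'=A+\tilde b\cdot\nabla$, with $A=\nabla\cdot(a'\nabla)$ and $\tilde b=b'-\operatorname{div}a'$. The operator $A$ is self-adjoint, and $\|g\|_\pm\asymp\|(1-hA)^{\pm1/2}g\|$. For $t\le1$ the spectral theorem gives
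$$\|e^{thA}g\|_+\le Ct^{-1/2}\|g\|,\quad \|e^{thA}g\|\le Ct^{-1/2}\|g\|_-,\quad \|e^{thA}g\|_+\le Ct^{-1}\|g\|_-.\tag{8}$$
Let $J_t=\int_0^te^{shA}ds$. Since $1\le(1+\lambda)(1-e^{-\lambda})/\lambda\le2$ for $\lambda>0$, we have $\|J_tg\|_+\le C\|g\|_-$ and $\|J_1g\|_+\ge c\|g\|_-$. Duhamel's formula reads
$$w_t=J_tG_t+\int_0^te^{(t-s)hA}\big(G_s-G_t+F_s+h\tilde b\cdot\nabla w_s\big)ds.$$
By (8),
$$\|w_t-J_tG_0\|_+\le C([G]+|F|_0)+C\sqrt h\int_0^t(t-s)^{-1/2}\|w_s\|_+ds.$$
The singular Gronwall inequality [11, Lemma 7.1.1] proves the first claim. Insert that claim in the last display at $t=1$. For small $h$ the term $C\sqrt h\|G_0\|_-$ can be absorbed, which proves the second. ∎

### Proof of (i) and (iii) in Case A

By (3), Lemma 4 applies to $\delta\mu$ with
$$G_t=\sqrt h\,\delta b+h\,\delta L\,\mu_t,\qquad F_t=0,$$
and to $\delta\chi$ with
$$G_t=\delta a+h\,\delta L\,\chi_t+\sqrt h\,\delta B\,\mu_t,\qquad F_t=\sqrt h\,B'\delta\mu_t.$$
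Both sources satisfy $[G]\le C\sqrt hD$, by (4), (7) and $\|\dot\mu\|_\infty\le C\sqrt h$. The second has $|F|_0\le C\sup_t\|\delta\mu_t\|_+$. The first part of Lemma 4 now gives $\sup_t\|\delta\Phi_t\|_+\le CD$.

The second part, applied to $\delta\mu$, gives
$$\sqrt h\|\delta b\|_-\le C(\|\delta\mu_1\|_++\sqrt hD).\tag{9}$$
By the first part, the right side of (9) also bounds $\sup_t\|\delta\mu_t\|_+$. Applying the second part to $\delta\chi$ then yields
$$\|\delta a\|_-\le C(\|\delta\Phi_1\|_++\sqrt hD).$$
Add the two inequalities and choose $h_0$ small. This proves (i).

By (2) and Lemma 2, $|R_x(S,v)-(v,S)|\le C\sqrt h\,|(S,v)|$. Decreasing $h_0$ proves (iii).

### Proof of (i) and (iii) in Case B

Here $\|\cdot\|_\pm$ are equivalent to the $H^{\pm1}$ norms. By (S) and interpolation, $\|P_tg-P_sg\|_{C^3}\le C|t-s|^\eta\|g\|_{C^{\beta'}}$. Lemma 4 with $G_t=h\,\delta L\,P_{ht}g$ therefore gives
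$$\sup_{t\le1}\|(P_{ht}-P'_{ht})g\|_+\le CD\|g\|_{C^{\beta'}}.\tag{10}$$
This proves the upper bound in (i).

Let $Le_k=-\lambda_ke_k$, with $(e_k)$ orthonormal in $L^2(\nu)$. By the min–max principle, at most $C_\Lambda$ eigenvalues satisfy $\lambda_k\le\Lambda$. By (G) and (S), $P_t$ maps $L^2$ to $C^{\beta+1}$ with norm at most $C_t$. Hence $\|e_k\|_{C^{\beta+1}}\le C_\Lambda$ when $\lambda_k\le\Lambda$.

We use two approximations, both uniform over $\Theta_{\rm rev}$.

First, for each $\varepsilon>0$ there is $\Lambda$ such that every $\varphi\in\mathcal T_1$ satisfies
$$\Big\|\varphi-\sum_{\lambda_k\le\Lambda}c_ke_k\Big\|_{C^3}\le\varepsilon\quad\text{for some }|c_k|\le1.\tag{11}$$
Indeed, $\|P_t\varphi-\varphi\|_{C^3}\le Ct^\eta$. The part of $P_t\varphi$ with eigenvalues above $\Lambda$ has $C^3$ norm at most $C_te^{-\Lambda t/2}$. Choose $t$ small and then $\Lambda$ large.

Second, Jackson's theorem gives $e_k^N\in\operatorname{span}\mathcal T_N$, with coefficients bounded by $C_\Lambda$, such that
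$$\|e_k-e_k^N\|_{C^{\beta'}}\le C_\Lambda N^{\beta'-\beta-1}\qquad(\lambda_k\le\Lambda).\tag{12}$$

Now use the identity
$$e^{-2\pi im\cdot x}\,\delta L\,e^{2\pi im\cdot x}=-4\pi^2m^\top\delta a\,m+2\pi i\,m\cdot\delta b,\qquad m\in\{0,1\}^d.$$
With (5), (7) and (11), it gives
$$D\le C\max_{\varphi\in\mathcal T_1}\|\delta L\,\varphi\|_-\le C\varepsilon D+C\sum_{\lambda_k\le\Lambda}\|\delta L\,e_k\|_-.$$
Duhamel's formula gives $(P_h-P_h')e_k=q_k(-L')\,\delta L\,e_k$, where
$$q_k(\lambda)=\int_0^he^{-(h-s)\lambda-s\lambda_k}ds\ge\frac{c_\Lambda}{1+\lambda}.$$
The operator $L'$ is self-adjoint in $L^2(\nu')$, and $\|(1-L')^{\pm1/2}g\|_{L^2(\nu')}\asymp\|g\|_\pm$. Therefore
$$\|\delta L\,e_k\|_-\le C_\Lambda\|(P_h-P_h')e_k\|_+.$$
Replacing $e_k$ by $e_k^N$ and using (10) and (12), we obtain
$$D\le\big(C\varepsilon+C_\Lambda N^{\beta'-\beta-1}\big)D+C_{\Lambda,N}\|\delta\Phi_1\|_+.$$

For (iii), let $\mathcal Jg=(hS:\nabla^2+\sqrt hv\cdot\nabla)g(x)$. The same exponential identity gives $|(S,v)|\le C\max_{\mathcal T_1}|\mathcal J\varphi|$. Using (11), the relation $e_k=e^{h\lambda_k}P_he_k$, and (12), we get
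$$|(S,v)|\le\big(C\varepsilon+C_\Lambda N^{\beta'-\beta-1}\big)|(S,v)|+C_{\Lambda,N}|R_x(S,v)|.$$
Choose $\varepsilon$ small and then $N$ large. This proves (i) and (iii).

### Proof of (ii)

In both cases $w=\delta\Phi$ solves
$$\dot w=hAw+\mathcal Kw+G_t.$$
Here $G$ collects the sources called $G$ above. The operator $\mathcal K$ is $h\tilde b\cdot\nabla$, together with the coupling $\sqrt hB'$ in Case A. By (5), $\|\mathcal Kg\|_-\le C\|g\|$.

We have shown that $\|w_t\|_++\|G_t\|_-\le CD$. The equation therefore gives $\|\dot w_{1/2}\|_-\le CD$. By (7) and Lemma 2, $\|\dot G_t\|_-\le CD$ on $[\frac12,1]$. Duhamel's formula for $\dot w$, together with (8), gives
$$\|\dot w_t\|\le CD(t-\tfrac12)^{-1/2}+C\int_{1/2}^t(t-s)^{-1/2}\|\dot w_s\|\,ds.$$
The singular Gronwall inequality yields $\|\dot w_1\|\le CD$. ∎

## 4. An extra derivative in normal directions

Because $b$ is only $C^{\beta-1}$, the function $U_1^x$ need not be smoother than $C^{\beta+1}$. The rate in Theorem 1(a) requires $\beta+2$ derivatives. We recover the missing one in the directions that determine $a$.

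Write $g\in\mathcal P^s_x$ if some polynomial $Q$ of degree less than $s$ satisfies $|g(y)-Q(y)|\le C|y-x|^s$ for $|y-x|\le1$. Put $\ell=\lfloor\beta\rfloor+2$.

**Lemma 5.** *Let $\Pi_x$ be the orthogonal projection onto the orthogonal complement of the vectors $\partial_iU_1^x(x)$, $1\le i\le d$. Then*
$$\sqrt h\,U_1^x\in\mathcal P_x^{\beta+1},\qquad h\,\Pi_xU_1^x\in\mathcal P_x^{\beta+2}.$$

*Proof.* The first claim follows from Lemma 2 and, in Case A, from (2). Note that $\sqrt h\,z\odot\mu_1=(y-x)\odot\mu_1$ and $\|\mu_1\|_{C^\beta}\le C$.

For the second claim, translate $x$ to $0$ and let $u$ be a coordinate of $h\Pi_xU_1^x$. Then $\nabla u(0)=0$, and $u$ is bounded in $C^{\beta+1}$ on the unit ball. Moreover $Lu$ is a coordinate of $\Pi_x\dot U_1^x$, so $Lu\in\mathcal P_0^\beta$ by Lemma 2. In Case A this uses
$$\dot U^x_1=(\dot\mu_1,\ z\odot\dot\mu_1+\dot\chi_1),\qquad \|h^{-1/2}\dot\mu_1\|_{C^{\beta-1}}\le C.$$

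Let $Q$ be the Taylor polynomial of $u$ of degree $\ell-1$, and let $v=u-Q$. Then $|\nabla^iv|\le C|y|^{\beta+1-i}$ for $i\le2$, and
$$a(0):\nabla^2v=Lu-a:\nabla^2Q-b\cdot\nabla Q-b\cdot\nabla v-(a-a(0)):\nabla^2v.$$
Every term on the right is in $\mathcal P_0^\beta$. For $b\cdot\nabla Q$ this holds because $\nabla Q(0)=0$.

Make a linear change of variables and subtract from $v$ a polynomial of degree at most $\ell$ with bounded coefficients. We may then assume that $\Delta v=F$, with $|F(y)|\le C|y|^\beta$, on a fixed ball $\mathbb B$ about $0$.

Let $\Gamma$ be the fundamental solution of $\Delta$. Let $K(y,w)$ be $\Gamma(y-w)$ minus its Taylor polynomial of degree $\ell$ at $y=0$. This kernel is homogeneous of degree $2-d$, also when $d=2$. For $|y|=1$ it is $O(|w|^{2-d-\ell})$ near $0$, is $O(|w|^{1-d-\ell})$ at infinity, and is locally integrable elsewhere. Since $\ell<\beta+2<\ell+1$, scaling gives
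$$\Big|\int_{\mathbb B}K(y,w)F(w)\,dw\Big|\le C|y|^{\beta+2}.$$
On $\mathbb B$, the difference between $v$ and this integral is a bounded harmonic function plus a polynomial with bounded coefficients. Taylor expansion of that difference finishes the proof. ∎

## 5. Regression along the trajectory

Put $\operatorname{cap}(\rho)=1$ for $d=1$, $\operatorname{cap}(\rho)=1/\log(1/\rho)$ for $d=2$, and $\operatorname{cap}(\rho)=\rho^{d-2}$ for $d\ge3$. Let $\rho\le\bar\rho:=1/(4d)$. Then $\operatorname{cap}(\rho)\ge\rho^{d-1}$.

Divide the cube of side $\rho$ centred at $x$ into $K^d$ equal cells. Choose $K=K(d,\ell)$ so that, for every polynomial of degree at most $\ell$, its modulus is at least half its maximum over the cube throughout some cell. This is possible by equivalence of norms on polynomials.

An index $j<n$ *visits* a cell if $X_{jh}$ lies in it modulo $\mathbb Z^d$. Let $\xi_j$ be the representative in the cell. The cube is *good* if every cell has at least $k_\rho=\lceil c_1n\rho^d\rceil$ visits.

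**Lemma 6.** *For a sufficiently small constant $c_1$ and $T\ge2H+2$,*
$$P(\text{the cube is not good})\le C\exp\big(-c\min\{n\rho^d,\ T\operatorname{cap}(\rho)\}\big).$$

*Proof.* Fix a cell and put $m=\lceil1/h\rceil$. Let $Z$ count its visits among $j=m,\dots,2m-1$. By (G) and the Markov property, for every starting point,
$$EZ\ge cm\rho^d,\qquad EZ^2\le2v\,EZ,$$
where
$$v=1+\frac1h\int_0^1\min(1,C\rho^dt^{-d/2})\,dt\le C\Big(1+\frac{\rho^d}{h\operatorname{cap}(\rho)}\Big).$$
With $\lambda=1/(2v)$ it follows that
$$Ee^{-\lambda Z}\le1-\tfrac12\lambda EZ\le e^{-c\lambda m\rho^d}.$$
Iterate over $\lfloor n/(2m)\rfloor\ge n/(4m)$ blocks. For small $c_1$, the total count $Z_{\rm tot}$ satisfies $Ee^{-\lambda Z_{\rm tot}}\le e^{-2c_1\lambda n\rho^d}$. Hence
$$P(Z_{\rm tot}\le c_1n\rho^d)\le e^{-c_1\lambda n\rho^d}.$$
Sum over the cells. ∎

Suppose that each visit has a response $Y_j$, known at time $(j+1)h$. Suppose that, given the past at time $jh$, it has mean $U(\xi_j)$ and variance at most $C$. On a good cube, fit a polynomial $\hat Q$ of degree at most $\ell$ by least squares, using only the *first* $k_\rho$ visits to each cell. By linearity $\hat Q=\hat Q_U+\hat Q_{\rm noise}$, where the two terms are the fits to $U(\xi_j)$ and to $Y_j-U(\xi_j)$.

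**Lemma 7.** *Let $i\le2$ and let $Q$ be any polynomial of degree at most $\ell$. On a good cube,*
$$\rho^i|\nabla^i(\hat Q_U-Q)(x)|\le C\sup_{\rm cube}|U-Q|.$$
*Moreover,*
$$E\big[1_{\rm good}\,\rho^{2i}|\nabla^i\hat Q_{\rm noise}(x)|^2\big]\le\frac C{n\rho^d}.$$

*Proof.* Use the monomials in $(y-x)/\rho$ as a basis, and divide the normal equations by $k_\rho$. By the choice of $K$, the Gram matrix is at least $cI$ on a good cube. At most $K^dk_\rho$ indices are selected, and the fit reproduces $Q$. This proves the first claim.

Whether $j$ is selected is known at time $jh$. So the noise term in the normal equations, defined whether or not the cube is good, is a sum of martingale differences. Its second moment is at most $C/k_\rho$. ∎

## 6. Upper bounds

We may assume that $T\ge T_0$ for a large constant $T_0$, since otherwise the claimed rates are bounded below. Put
$$r_p=(h^p/n)^{1/(2\beta+d+2p)}\quad(p=0,1,2),\qquad r_b=T^{-1/(2\beta+d-2)}.$$
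These numbers are small when $T_0$ is large. Each $r_p$ is a weighted geometric mean of $r_0$ and $\sqrt h$. In particular, $\sqrt h>r_0$ implies $r_0\le r_1\le r_2\le\sqrt h$.

### 6.1 The pilot estimator

The responses $Y_j=\Xi^{X_{jh}}(X_{(j+1)h})$ have conditional mean $\Phi_1(X_{jh})$. Their conditional variance is bounded, by the Burkholder–Davis–Gundy inequality in Case A. Let $F_\theta=(\Phi_1,\sqrt h\nabla\Phi_1)$.

Fix a base bandwidth $r\in[n^{-1/d},\bar\rho]$. At each $x$ use the smallest good cube with side among the numbers $\rho_i=2^ir\le\bar\rho$. Put $\hat F(x)=(\hat Q(x),\sqrt h\nabla\hat Q(x))$, or $\hat F(x)=0$ if no cube is good.

By Lemmas 2 and 7, the bias at scale $\rho$ is at most $C\rho^\beta$. For the gradient this uses $\sqrt h\|\Phi_1\|_{C^{\beta+1}}\le C$. A larger scale is used only if the preceding one is not good. Hence
$$E|\hat F(x)-F_\theta(x)|^2\le Cr^{2\beta}+C\sum_i\Big(\frac{1+h/\rho_i^2}{n\rho_i^d}+\rho_i^{2\beta}P(\rho_i\text{ is not good})\Big).\tag{13}$$
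We have
$$\sum_i\rho_i^{2\beta}e^{-cn\rho_i^d}\le Cr^{2\beta},\qquad \sum_i\rho_i^{2\beta}e^{-cT\operatorname{cap}(\rho_i)}\le C\kappa_d(c'T).$$
For $d=2$ the second bound follows from $\rho^\beta e^{-cT/\log(1/\rho)}\le e^{-2\sqrt{c\beta T}}$.

Take $r=\max(r_0,r_1)$. Then (13) and Lemma 6 give
$$E\|\hat F-F_\theta\|^2\le C\epsilon_n^2,\qquad \epsilon_n^2:=r_0^{2\beta}+r_1^{2\beta}+\kappa_d(cT).$$
Choose a finite $\epsilon_n$-net of $\mathcal F$ for the distance $\|F_\theta-F_{\theta'}\|=\|\delta\Phi_1\|_+$. Let $\tilde\theta$ minimize $\|\hat F-F_{\theta'}\|$ over this net. Then $\|F_{\tilde\theta}-F_\theta\|\le2\|\hat F-F_\theta\|+\epsilon_n$. Theorem 3(i) gives
$$E\,D(\tilde\theta,\theta)^2\le C\epsilon_n^2.\tag{14}$$

### 6.2 Proof of (b)

We also estimate the invariant density. Let $\hat\nu$ be the trigonometric polynomial with coefficients
$$\hat\nu_k=n^{-1}\sum_{j<n}e^{-2\pi ik\cdot X_{jh}},\qquad |k|\le1/r_0.$$
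Let $k\ne0$ and $g=e^{-2\pi ik\cdot x}-\nu_k$. If $\int\phi\nu=0$, integration by parts and Poincaré's inequality give $|\int g\phi\nu|\le C|k|^{-1}\|\nabla\phi\|$. Thus $\langle g,(-L)^{-1}g\rangle_\nu\le C|k|^{-2}$.

Under the stationary law, the spectral theorem and the inequality
$$\frac{1+e^{-h\lambda}}{1-e^{-h\lambda}}\le1+\frac2{h\lambda}$$
give
$$E|\hat\nu_k-\nu_k|^2\le\frac Cn\Big(1+\frac1{h|k|^2}\Big).$$
The same bound holds for the uniform initial law, because $\nu\ge c$. Consequently
$$E\,h\|\nabla(\hat\nu-\nu)\|_-^2\le C(n^{-1}r_0^{-d}+r_0^{2\beta})\le Cr_0^{2\beta}.$$

Add $\sqrt h\|\nabla(\hat\nu-\nu')\|_-$ to the criterion defining $\tilde\theta$, and take the net for the correspondingly enlarged distance. With $\theta'=\tilde\theta$ we obtain
$$E\big[D^2+h\|\nabla\delta\nu\|_-^2\big]\le C\epsilon_n^2.$$
In $\Theta_{\rm iso}$ we have $\nabla f=b-f\nabla\nu/\nu$. Hence
$$\nabla\delta f=\delta b-\frac{\nabla\nu}\nu\,\delta f-\frac{f'}\nu\nabla\delta\nu+\frac{f'\nabla\nu'}{\nu\nu'}\,\delta\nu.$$
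Since $\delta\nu$ has mean zero, $\|\delta\nu\|_-\le\|\nabla\delta\nu\|_-$. Parseval's identity and (5) now give
$$\|\delta f\|^2=\|\delta f\|_-^2+h\|\nabla\delta f\|_-^2\le C\big(D^2+h\|\nabla\delta\nu\|_-^2\big).$$
This proves the upper bound in (b).

### 6.3 Proof of (a) and (c) when $\sqrt h\le r_0$

Here $r_1\le r_0$ and $h^\beta\le r_0^{2\beta}$. The upper bound in (a) follows from (6) and (14).

For the drift, note that we are in Case A when $T_0$ is large, and that $r_b\ge r_0\ge\sqrt h$. Repeat Section 6.1 with base bandwidth $r_b$, multiplying the $\mu$-components of $\hat F$ and $F_\theta$ by $h^{-1/2}$.

Since $\|\mu_1\|_{C^{\beta-1}}\le C\sqrt h$ and $\|\mu_1\|_{C^\beta}\le C$, the reweighted target is bounded. The bias at scale $\rho$ is at most $C\rho^{\beta-1}$, and the noise has second moment at most $C/(T\rho^d)$. Lemma 6 bounds the probability that a cube is not good by $Ce^{-cT\rho^d}$, and $Tr_b^d\ge1$. The analogue of (13) is therefore at most $Cr_b^{2\beta-2}$.

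Minimize the reweighted criterion over a net of mesh $r_b^{\beta-1}$. By Theorem 3(i), the minimizer satisfies
$$E\big[h^{-1}\|\delta\mu_1\|_+^2+D^2\big]\le Cr_b^{2\beta-2}.$$
By (9) and (6),
$$E\|\delta b\|^2\le C(r_b^{2\beta-2}+h^{\beta-1})\le Cr_b^{2\beta-2}.$$

### 6.4 Proof of (a) and (c) when $\sqrt h>r_0$

Now $T>r_0^{-(2\beta+d-2)}$, so $\epsilon_n^2\le Cr_1^{2\beta}$. Let $\hat V$ be the function $\dot\Phi_1$ computed from the pilot $\tilde\theta$. Theorem 3(ii) and (14) give
$$E\|\hat V-\dot\Phi_1\|^2\le Cr_1^{2\beta}.\tag{15}$$

Fix $\rho\in\{r_1,r_2\}$ and a point $x$. On the cube of side $\rho$ use the responses
$$Y_j=\Xi^x(\xi_j+X_{(j+1)h}-X_{jh}).$$
They have conditional mean $U_1^x(\xi_j)$. Their conditional variance is bounded because $\rho\le\sqrt h$. Also $n\rho^d\ge\rho^{-2\beta}$ and $T\operatorname{cap}(\rho)\ge n\rho^{d+1}\ge\rho^{1-2\beta}$. So the cube is good except with probability $C\rho^{2\beta}$.

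Define $\hat R$ like $R=R_x$, with $\hat Q$ in place of $U_1^x$. Let $(\hat S,\hat v)$ be the minimum-norm least squares solution of
$$\hat R(S,v)=\hat V(x).$$
Put $\hat a(x)=\hat S$ and $\hat b(x)=\hat v/\sqrt h$, with entries clipped to $[-M,M]$. Set both to zero if the cube is not good.

Write $\hat R=R+\mathcal B+\mathcal N$, where $\mathcal N$ comes from $\hat Q_{\rm noise}$. Subscripts $1$ and $2$ denote the blocks acting on $v$ and on $S$. Lemmas 5 and 7 give
$$|\mathcal B_1|+|\Pi_x\mathcal B_2|\le C\rho^\beta,\qquad |\mathcal B_2|\le C\sqrt h\,\rho^{\beta-1},$$
$$E[1_{\rm good}|\mathcal N|^2]\le Cs_\rho,\qquad s_\rho:=\frac{h^2}{n\rho^{d+4}}.$$
For large $T_0$ we have $|\mathcal B|\le c_0/4$. Let $\Omega$ be the event that the cube is good and $|\mathcal N|\le c_0/4$. Then $P(\Omega^c)\le C(\rho^{2\beta}+s_\rho)$. On $\Omega$, Theorem 3(iii) shows that the smallest singular value of $\hat R$ is at least $c_0/2$.

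The large part of the bias lies in the range of $R_1$, so it acts as a change of drift. Precisely, write $a,b$ for their values at $x$ and define $\zeta$ by
$$R_1\zeta=(I-\Pi_x)\mathcal B_2a.$$
Theorem 3(iii) gives $|\zeta|\le C\sqrt h\rho^{\beta-1}$. By (1),
$$\hat R(a,\sqrt hb-\zeta)=\dot\Phi_1(x)+\Pi_x\mathcal B_2a+\mathcal B_1(\sqrt hb-\zeta)+\mathcal N(a,\sqrt hb-\zeta).$$
On $\Omega$ it follows that
$$|\hat S-a|+|\hat v-\sqrt hb+\zeta|\le C\big(|\hat V(x)-\dot\Phi_1(x)|+\rho^\beta+|\mathcal N|\big).$$
Square, take expectations and integrate in $x$. Using (15), and boundedness on $\Omega^c$, we obtain
$$E\|\hat a-a\|^2\le C(\rho^{2\beta}+s_\rho),\qquad E\|\hat b-b\|^2\le C(\rho^{2\beta-2}+s_\rho/h).$$
For $\hat a$ take $\rho=r_2$, so that $s_\rho=r_2^{2\beta}$. For $\hat b$ take $\rho=r_1$, so that $s_\rho/h=r_1^{2\beta-2}$. All the upper bounds are proved. ∎

## 7. Lower bounds

### 7.1 Transition densities for oscillating coefficients

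Let $\gamma_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/(4t)}$ and $\bar\gamma_t=\gamma_{3t/2}$. Then $\bar\gamma_s*\bar\gamma_t=\bar\gamma_{s+t}$ and $|\nabla^k\gamma_t|\le C_kt^{-k/2}\bar\gamma_t$.

**Lemma 8.** *There is $\epsilon_0>0$ with the following property. Let $r\le1$ and $\epsilon\le\epsilon_0r^2$. Let $\Psi$ be a smooth periodic symmetric matrix field with $\|\nabla^k\Psi\|_\infty\le\epsilon r^{2-k}$ for $0\le k\le4$. Put $a=I+\Delta\Psi$ and $L=\nabla\cdot(a\nabla)$. Then the transition density on $\mathbb R^d$ satisfies, for $t\le H$,*
$$|p_t(x,y)-\gamma_t(x-y)|\le C\epsilon\,\omega(t)\,\bar\gamma_t(x-y),\qquad \omega(t)=\min(1,r^2/t)^{q/2}.$$
*Here $q=1$ in general, and $q=2$ if $\operatorname{div}\Psi=0$.*

*Proof.* Put $m(t)=\sup_{x,y}|p_t(x,y)-\gamma_t(x-y)|/\bar\gamma_t(x-y)$.

*Short times.* Let $Z_t(x,y)$ be the Gaussian kernel with the diffusion matrix frozen at $y$, and let $K_t=(L_x-\partial_t)Z_t$. Since $|a-I|\le C\epsilon$ and $|\nabla a|\le C\epsilon/r$,
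$$|Z_t-\gamma_t|\le C\epsilon\bar\gamma_t,\qquad |K_t|\le C\epsilon r^{-1}t^{-1/2}\bar\gamma_t.$$
Levi's parametrix series [6, Ch. 1] is $p=Z+\sum_{k\ge1}Z\circledast K^{\circledast k}$, where $\circledast$ is space–time convolution. Its $k$th term is at most
$$\frac{C\,(C\epsilon\sqrt t/r)^k}{\Gamma(1+k/2)}\,\bar\gamma_t,$$
with $\Gamma$ now the gamma function. Hence $m(t)\le C\epsilon$ for $t\le2r^2$.

*Doubling the time.* Let $t\ge r^2$ and $\mathcal D_t=P_t-e^{t\Delta}$. Then
$$\mathcal D_{2t}=\mathcal D_te^{t\Delta}+e^{t\Delta}\mathcal D_t+\mathcal D_t^2.$$
The kernel of the last term is bounded by $m(t)^2\bar\gamma_{2t}$. The first two kernels are transposes of each other, because $L$ is symmetric. With $g_s=\gamma_{2t-s}(\cdot-y)$, Duhamel's formula shows that the first equals
$$\int_0^tP_s\big[\Delta\Psi:\nabla^2g_s+\Delta(\operatorname{div}\Psi)\cdot\nabla g_s\big](x)\,ds.$$
Replacing $P_s$ by $e^{s\Delta}$ changes this by at most $\mathcal E(t)\,\bar\gamma_{2t}(x-y)$, where
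$$\mathcal E(t)=C\epsilon\big(t^{-1}+1_{\{q=1\}}r^{-1}t^{-1/2}\big)\int_0^tm(s)\,ds.$$

To bound what remains, let $F_s$ be a spatial derivative of $g_s$ of order $k$, and let $\phi$ be smooth and periodic. Since $(\partial_s+\Delta)F=0$,
$$F\Delta\phi=(\partial_s+\Delta)(\phi F)-2\nabla\cdot(\phi\nabla F)+2\phi\Delta F.$$
Apply $e^{s\Delta}$ and integrate over $[0,t]$. The first term gives $e^{t\Delta}(\phi F_t)-\phi F_0$. In the second, move the divergence onto the heat kernel, which costs an integrable factor $s^{-1/2}$. This yields
$$\Big|\int_0^te^{s\Delta}(F_s\Delta\phi)(x)\,ds\Big|\le C\|\phi\|_\infty t^{-k/2}\,\bar\gamma_{2t}(x-y).$$
Use this with $k=2$ for the entries of $\Psi$, and with $k=1$ for those of $\operatorname{div}\Psi$. We obtain
$$m(2t)\le C_1\epsilon\,\omega(t)+2\mathcal E(t)+m(t)^2.\tag{16}$$

*Induction.* Choose $C_2\ge\max(1,4C_1)$ so that $m\le C_2\epsilon\omega$ on $(0,2r^2]$. Suppose this bound holds on $(0,t]$, where $r^2\le t\le H$. For both values of $q$ we then have $\mathcal E(t)\le CC_2\epsilon^2$ and $m(t)^2\le C_2^2\epsilon^2$. Also $\epsilon\le\epsilon_0r^2\le\epsilon_0H\omega(t)$.

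For small $\epsilon_0$, (16) therefore gives
$$m(2t)\le2C_1\epsilon\,\omega(t)\le C_2\epsilon\,\omega(2t).$$
Induction over dyadic intervals finishes the proof. ∎

The integral $\int\bar\gamma_h^2/\gamma_h$ is finite and independent of $h$. Bounding each conditional Kullback–Leibler divergence by the $\chi^2$ divergence and using the chain rule, we get
$$\mathrm{KL}(\mathbb P_a\,\|\,\mathbb P_I)\le Cn\epsilon^2\min(1,r^2/h)^q\tag{17}$$
for the laws of the observations.

### 7.2 The hypotheses

Fix a nonzero $\psi\in C_c^\infty((0,1)^d)$. Put
$$\Psi^{(1)}=\psi I,\qquad \Psi^{(2)}=(\Delta\psi)I-\nabla^2\psi\quad(d\ge2).$$
Then $\operatorname{div}\Psi^{(2)}=0$. Also $\Delta\Psi^{(2)}\ne0$, since its trace is $(d-1)\Delta^2\psi$.

Let $r\le1/(20d)$ be the reciprocal of an integer. For $\tau\in\{0,1\}^{r^{-d}}$ define, periodically,
$$\Psi_\tau(x)=c_*r^{\beta+2}\sum_k\tau_k\Psi^{(q)}(x/r-k),\qquad a_\tau=I+\Delta\Psi_\tau,\qquad b_\tau=\operatorname{div}a_\tau.$$
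For a small constant $c_*$ these parameters lie in $\Theta_{\rm rev}$, with $\nu=1$. For $q=1$ they lie in $\Theta_{\rm iso}$, and for $q=2$ they have $b_\tau=0$. Lemma 8 applies with $\epsilon=Cc_*r^\beta$.

With $|\tau-\tau'|$ the Hamming distance,
$$\|a_\tau-a_{\tau'}\|^2\asymp c_*^2r^{2\beta+d}|\tau-\tau'|.$$
For $q=1$ we also have $\|b_\tau-b_{\tau'}\|^2\asymp c_*^2r^{2\beta-2+d}|\tau-\tau'|$.

### 7.3 The noise terms

Take the largest admissible $r\le\max(r_0,r_q)$. Then $r\asymp\max(r_0,r_q)$ and
$$nr^{2\beta+d}\min(1,r^2/h)^q\le1.$$
By (17), $\mathrm{KL}(\mathbb P_\tau\|\mathbb P_0)\le Cc_*^2r^{-d}$.

The Varshamov–Gilbert lemma gives at least $2^{r^{-d}/8}$ nonzero vectors $\tau$ whose distances from each other and from $0$ are at least $r^{-d}/8$. For small $c_*$, Fano's method [21, Lemma 2.9 and Theorem 2.5] gives
$$\mathcal R_a\ge c\max(r_0,r_q)^{2\beta}.$$
These are the first two terms of (a) for $q=2$, and of (b) for $q=1$. The same argument with $q=1$ gives $\mathcal R_b\ge cr_1^{2\beta-2}$.

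For the other term in (c), take
$$a=I,\qquad b_\tau=\nabla\Big(c_*r^\beta\sum_k\tau_k\psi(x/r-k)\Big).$$
These parameters lie in $\Theta_{\rm iso}$. By Girsanov's theorem, $\mathrm{KL}(\mathbb P_\tau\|\mathbb P_0)\le Cc_*^2Tr^{2\beta-2}$, even for continuous observations. Take the largest admissible $r\le r_b$. Fano's method gives $\mathcal R_b\ge cr_b^{2\beta-2}$.

### 7.4 The term $\kappa_d(T)$

Use either family of Section 7.2. Let $\mathcal Q_k$ be the closed cube of side $r$ carrying the $k$th bump. Let $A_k$ be the event that $X$ modulo $\mathbb Z^d$ avoids $\mathcal Q_k$ throughout $[0,T]$.

There is a periodic Lipschitz function $0\le\phi\le1$, vanishing near $\mathcal Q_k$, with
$$\|\phi\|^2\ge\tfrac12,\qquad \|\nabla\phi\|^2\le C\operatorname{cap}(r).$$
Take it radial about the centre of $\mathcal Q_k$ and zero up to radius $d\cdot r$. It then rises to $1$ linearly up to twice that radius if $d\ge3$, logarithmically up to radius $1/4$ if $d=2$, and linearly up to radius $1/4$ if $d=1$.

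Let $L_k$ be the self-adjoint generator on the torus killed on $\mathcal Q_k$. Positivity of its semigroup and Jensen's inequality for the spectral measure give
$$\mathbb P_\tau(A_k)=\langle1,e^{TL_k}1\rangle\ge\langle\phi,e^{TL_k}\phi\rangle\ge\tfrac12e^{-CT\operatorname{cap}(r)}.$$

Suppose that $\tau$ and $\tau'$ differ only at $k$. Their coefficients agree outside $\mathcal Q_k$, so their path laws agree on $A_k$. Every estimator therefore satisfies
$$E_\tau\|\hat a-a_\tau\|^2_{L^2(\mathcal Q_k)}+E_{\tau'}\|\hat a-a_{\tau'}\|^2_{L^2(\mathcal Q_k)}\ge cr^{2\beta+d}e^{-CT\operatorname{cap}(r)}.$$
Average over $\tau$ and sum over $k$ to obtain
$$\mathcal R_a\ge cr^{2\beta}e^{-CT\operatorname{cap}(r)}.$$
Choose $r\asymp T^{-1/(d-2)}$ for $d\ge3$, $r\asymp e^{-\sqrt T}$ for $d=2$, and $r\asymp1$ for $d=1$. This gives $\mathcal R_a\ge c\kappa_d(CT)$, even for continuous observations. Theorem 1 is proved. ∎
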